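\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\OO{{\mathcal O}}
\def\PP{{\mathcal P}}
\def\N{{\rm N}}
\def\GL{{\rm GL}}
\def\Gal{{\rm Gal}}
\def\Cl{{\rm Cl}}
\def\Li{{\rm Li}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title[The Brauer--Manin obstruction for Thue equations]{The Brauer--Manin obstruction decides almost all Thue equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any fixed degree $n\geq 3$, we show that $100\%$ of the locally soluble Thue equations $F(x,y)=h$ have a Brauer--Manin obstruction, when the pairs $(F,h)$ are ordered by height. We also show that, for every irreducible $F$, $100\%$ of the integers $h$ that escape this obstruction are represented by $F$. The second result holds for all norm form equations.
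\end{abstract}

\maketitle

\section{Introduction}

Let
$$F(x,y)=a_0x^n+a_1x^{n-1}y+\dots+a_ny^n\in\Z[x,y]$$
be a form of degree $n\geq3$, and let $h$ be a nonzero integer. We will prove that class field theory almost always decides whether the {\it Thue equation}
\begin{equation}\label{thue}
F(x,y)=h
\end{equation}
can be solved in integers.

Equation \eqref{thue} is {\it locally soluble} if it has a solution $\mathbf x_\infty\in\R^2$ and a solution $\mathbf x_p\in\Z_p^2$ for every prime $p$. Let $\mathcal X$ be the affine variety over $\Q$ that it defines. We call the equation {\it unobstructed} if the local solutions can be chosen so that
\begin{equation}\label{BM}
\sum_v{\rm inv}_v\,\mathcal A(\mathbf x_v)=0\qquad\text{for every }\mathcal A\in{\rm Br}(\mathcal X).
\end{equation}
Every equation with an integer solution is unobstructed. A locally soluble equation for which no such choice exists has an (integral) {\it Brauer--Manin obstruction}; see \cite{CTX}.

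The exponential local-global conjecture of Skolem \cite{Sk}, and its geometric form due to Harari and Voloch \cite{HV}, lead one to expect that every unobstructed Thue equation is soluble. We prove two statistical forms of this prediction. Put $H(F)=\max_i|a_i|$, and define the {\it height} of \eqref{thue} to be $\max\{H(F),|h|\}$.

\begin{thm}\label{mainA}
Let $n\geq3$. When Thue equations of degree $n$ are ordered by height, $100\%$ of those that are locally soluble have a Brauer--Manin obstruction.
\end{thm}

Thus the obstruction accounts for $100\%$ of the failures of the integral Hasse principle in each degree. Since soluble equations are rare, they could still be far outnumbered by equations that are unobstructed and insoluble. Our second theorem shows that this happens for no irreducible form. Its second part uses the following weak form of the generalized Riemann hypothesis.

\medskip\noindent{\bf Hypothesis Z.} There is a $\vartheta<1$ such that no Dedekind zeta function has a zero with real part greater than $\vartheta$.

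\begin{thm}\label{mainB}
Let $F\in\Z[x,y]$ be any irreducible binary form of degree $n\geq3$.
\begin{enumerate}[{\rm (i)}]
\item There is an $\eta=\eta(F)>0$ such that $F(x,y)=h$ is unobstructed and insoluble for only $O_F(Z^{2/n-\eta})$ integers $h$ with $0<|h|\leq Z$.
\item If Hypothesis Z holds, then at most $(\log Z)^{O_F(\log\log\log Z)}$ of these integers are free of $n$-th powers.
\end{enumerate}
\end{thm}

By a theorem of Stewart and Xiao \cite{SX}, the number of integers $|h|\leq Z$ represented by $F$ is asymptotic to $C_FZ^{2/n}$, with $C_F>0$. Part (i) shows that the unobstructed $h$ obey the same asymptotic formula, with the same constant. In other words, $100\%$ of the unobstructed equations $F(x,y)=h$ have an integer solution.

The proof works in any number of variables. A {\it norm form} is a form
\begin{equation}\label{normform}
F(x_1,\dots,x_k)=a\,\N_{K/\Q}(\omega_1x_1+\dots+\omega_kx_k)\in\Z[x_1,\dots,x_k],
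\end{equation}
where $k\geq2$, $K$ is a number field of degree $n$, $a\in\Q^\times$, and $\omega_1,\dots,\omega_k\in K$ are linearly independent over $\Q$. The definitions above carry over to the equations $F(\mathbf x)=h$.

\begin{thm}\label{mainC}
For every norm form \eqref{normform} there is an $\eta>0$ such that $F(\mathbf x)=h$ is unobstructed and insoluble for only $O_F(Z^{k/n-\eta})$ integers $h$ with $0<|h|\leq Z$. Consequently $F$ represents $100\%$ of the integers $h$ for which $F(\mathbf x)=h$ is unobstructed.
\end{thm}

In Theorem \ref{mainA} the integer $h$ may be restricted to a much shorter range, and quartic forms may be ordered by their invariants. For a binary quartic form with the classical invariants $I$ and $J$, let $\mathcal H(F)=\max\{|I|^3,J^2/4\}$ be the height of Bhargava and Shankar \cite{BS}.

\begin{thm}\label{mainD}
For every $n\geq3$ there is a $c>0$ with the following property. Let $X\to\infty$ and $\exp((\log\log X)^3)\leq Z\leq X$. For $100\%$ of the forms $F$ of degree $n$ with $H(F)\leq X$, the proportion of unobstructed equations among the locally soluble equations $F(x,y)=h$, $0<|h|\leq Z$, is at most $\exp(-c\sqrt{\log Z})$. The same holds for $100\%$ of the $\GL_2(\Z)$-classes of irreducible quartic forms with $\mathcal H(F)<X^6$.
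\end{thm}

Everything above is unconditional except Theorem \ref{mainB}(ii). Zero-free half-planes have recently been announced for Dirichlet $L$-functions and for Hecke $L$-functions \cite{OAI,Liu}, but we do not rely on that work. We do not prove that {\it every} unobstructed Thue equation is soluble, and our method does not give Theorem \ref{mainA} for a single fixed $h$.

Akhtari and Bhargava \cite{AB} proved that, for fixed $h$, a positive proportion of the Thue equations of each degree fail the integral Hasse principle. Akhtari \cite{Ak} proved this for quartic forms ordered by $\mathcal H$, Bengoechea \cite{Be} treated several $h$ at once, and Faye \cite{Fa} obtained the proportion $100\%$ on average over $h$. These arguments rest on upper bounds for the number of solutions, and they do not exhibit an obstruction. For the related equations $z^2=F(x,y)$ of large degree, Bhargava \cite{Bh} and Swaminathan \cite{Sw} found Brauer--Manin obstructions for a large proportion of forms, but not for $100\%$ in a fixed degree.

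The obstruction is known to be the only one for norm forms with $k=n$; see \cite{Ha}. Skolem's conjecture is known for groups of rank one \cite{BBL}. Bert\'ok and Hajdu \cite{BH} proved a version of it for almost all right-hand sides of a given exponential equation. They compare the exceptions with all insoluble equations, whereas Theorems \ref{mainB} and \ref{mainC} compare them with the much sparser set of soluble ones.

Like Bert\'ok and Hajdu, we use large moduli $m$ for which $(\Z/m\Z)^\times$ has very small exponent. Such moduli go back to Prachar \cite{Pr}; see also \cite{EPS}. Poonen's heuristic for curves \cite{Po} rests on the same principle. The units of $K$ occupy only $m^{o(1)}$ classes modulo such an $m$. We show that each class confines the counterexamples to a linear subspace of $K$, and that the subspaces of full dimension are multiplicative translates of a single one. We then break up these translates with a second modulus, chosen by Kummer theory. For Theorem \ref{mainA} the field varies and its units may be enormous. There we work with ideals, and use a large sieve argument in the manner of Linnik and of Duke and Kowalski \cite{DK}; see \cite{LTZ} for related results on families of fields.

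In Section \ref{pseudosec} we turn condition \eqref{BM} into congruences. Section \ref{modsec} quotes the forms of the Chebotarev theorem that we need and constructs the moduli. Theorems \ref{mainB} and \ref{mainC} are proved in Section \ref{countsec}. Section \ref{sievesec} contains the large sieve argument, and Section \ref{localsec} shows that most forms represent many integers locally. In Section \ref{finalsec} we deduce Theorems \ref{mainA} and \ref{mainD}.

\section{Pseudo-solutions of Norm Form Equations}\label{pseudosec}

Let $F$ be a norm form \eqref{normform}. An irreducible binary form is the case $k=2$, $a=a_0$, $(\omega_1,\omega_2)=(1,-\theta)$, where $F(\theta,1)=0$ and $K=\Q(\theta)$. We write $\OO$ for the ring of integers of $K$, $\OO_p=\OO\otimes\Z_p$, and $\N=\N_{K/\Q}$. For any number field $E$, the absolute value of its discriminant is denoted by $D_E$.

The following standard consequence of reciprocity is our only use of the Brauer group.

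\begin{lemma}\label{CFT}
Suppose that local solutions $\mathbf x_v=(x_{1,v},\dots,x_{k,v})$ of $F(\mathbf x)=h$ satisfy \eqref{BM}, and put $z_v=\sum_i\omega_ix_{i,v}\in K\otimes\Q_v$. For every $m\geq1$ there is a $\gamma_m\in K^\times$ such that $z_\infty/\gamma_m$ is positive at every real place of $K$, and
$$z_p/\gamma_m\in\OO_p^\times\cap(1+m\OO_p)\qquad\text{for every prime }p.$$
Moreover $a\N(\gamma_m)=h$.
\end{lemma}

\begin{proof}
Each $z_v$ has norm $h/a$, and almost every $z_p$ is integral. Hence $(z_v)$ is an id\`ele of $K$. The function $z=\sum\omega_ix_i$ is invertible on $\mathcal X_K$. For a character $\chi\in H^1(K,\Q/\Z)$, let $\mathcal A\in{\rm Br}(\mathcal X)$ be the corestriction of the cyclic algebra $(\chi,z)$. Up to sign, the sum in \eqref{BM} is the value of $\chi$ at the Artin symbol of $(z_v)$. So this symbol is trivial in every abelian extension of $K$. Applying this to the narrow ray class field modulo $m$, we obtain $\gamma_m$. The rational number $h/(a\N(\gamma_m))$ is positive and is a unit at every prime, so it equals $1$.
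\end{proof}

Extend $\omega_1,\dots,\omega_k$ to a basis $\omega_1,\dots,\omega_n$ of $K$, and let $\|\cdot\|$ be the Euclidean norm in this basis. Put
$$\Lambda=\Z\omega_1+\dots+\Z\omega_n,\qquad M=\Z\omega_1+\dots+\Z\omega_k,\qquad V=\Q M,$$
so that $\Lambda\cap V=M$. Fix $m_0\geq1$ such that $m_0\OO\Lambda\subseteq\Lambda$ and $\Lambda\otimes\Z_p=\OO_p$ for $p\nmid m_0$. Let $U$ be the group of units of $\OO$ that are congruent to $1$ modulo $m_0$ and positive at all real places. It has finite index in $\OO^\times$ and is generated by at most $n$ elements. Its elements have norm $1$ and preserve $\Lambda$. For $m$ prime to $m_0$, the action of $u\in U$ on $\Lambda/m\Lambda$ depends only on $u$ modulo $m\OO$.

\medskip\noindent{\bf Definition.} A nonzero $\gamma\in\Lambda$ is a {\it pseudo-solution} if for every $m$ prime to $m_0$ there is a $u\in U$ with
\begin{equation}\label{pseudo}
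u\gamma\in M+m\Lambda.
\end{equation}
It is {\it spurious} if $U\gamma\cap V=\emptyset$. We denote by $\mathcal S(Y)$ the set of spurious pseudo-solutions with $\|\gamma\|\leq Y$.

\begin{lemma}\label{spurious}
If $F(\mathbf x)=h$ is unobstructed and insoluble, then $h=a\N(\gamma)$ for a spurious pseudo-solution $\gamma$ with $\|\gamma\|\ll_F|h|^{1/n}$.
\end{lemma}

\begin{proof}
Take $\gamma=\gamma_{m_0}$ in Lemma \ref{CFT}. For every $p$ we have $\gamma\in(1+m_0\OO_p)z_p\subseteq\Lambda\otimes\Z_p$, so $\gamma\in\Lambda$. Given $m$, the quotient $u=\gamma_{mm_0}/\gamma$ lies in $U$, and $u\gamma\in z_p+m\Lambda\otimes\Z_p$ for every $p$. This gives \eqref{pseudo}. An element of $U\gamma\cap V$ would lie in $M$ and have norm $h/a$, and so would be an integer solution. Thus $\gamma$ is spurious. All these properties are preserved on multiplying $\gamma$ by an element of $U$, and by Dirichlet's unit theorem we can arrange that $\|\gamma\|\ll|\N(\gamma)|^{1/n}$.
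\end{proof}

\section{On Moduli with Small Exponent}\label{modsec}

For squarefree $m$, let $\lambda(m)$ be the least common multiple of the numbers $q-1$, where $q$ runs over the primes dividing $m$. We make $\lambda(m)$ small by Prachar's pigeonhole argument.

\begin{lemma}\label{prachar}
Let $\PP$ be a set of primes, $\mathcal D$ a finite set of positive integers, and $T$ a positive integer. Suppose that, for each $d\in\mathcal D$, the interval $(dT,2dT]$ contains at least $\alpha T$ primes $q\in\PP$ with $q\equiv1\pmod d$. Then there is an integer $j\in[T,2T)$ such that $dj+1\in\PP$ for at least $\alpha|\mathcal D|$ elements $d\in\mathcal D$.
\end{lemma}

\begin{proof}
Each such $q$ equals $dj+1$ with $T\leq j<2T$, and there are $T$ possible values of $j$.
\end{proof}

Let $E/K'$ be an abelian extension of number fields with $E\neq\Q$, and let $g\in\Gal(E/K')$. Denote by $\pi_g(t)$ the number of primes of $K'$ of norm at most $t$ that are unramified in $E$ and have Frobenius element $g$. Put $n'=[K':\Q]$ and $\mathcal C=D_{K'}\mathcal Q\,(n')^{n'}$, where $\mathcal Q$ is the largest norm of the conductor of a character of $\Gal(E/K')$.

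\begin{thm}[Thorner--Zaman \cite{TZ}, Theorem 1.4]\label{TZthm}
There are absolute constants $c_1,c_2>0$ such that, for $t\geq\mathcal C^{c_1}$,
$$\pi_g(t)=\frac{\Li(t)-\theta_1\Li(t^{\beta})}{[E:K']}\left(1+O\left(e^{-c_2\log t/\log\mathcal C}+e^{-\sqrt{c_2\log t/n'}}\right)\right).$$
Here either $\theta_1=0$, or $\theta_1=\pm1$ and $\beta<1$ is a real zero of the $L$-function of a real character of $\Gal(E/K')$.
\end{thm}

Under Hypothesis Z, where we may assume $\vartheta\geq1/2$, we have
\begin{equation}\label{LO}
\pi_g(t)=\frac{\Li(t)}{[E:K']}+O\left(t^{\vartheta}\log\left(D_E\,t^{[E:\Q]}\right)\right).
\end{equation}
For $\vartheta=1/2$ this follows from Theorem 1.1 of Lagarias and Odlyzko \cite{LO}. Their proof uses the hypothesis only to bound the terms $t^\rho/\rho$ of the explicit formula, and it applies to any $\vartheta$.

Let $L$ be the Galois closure of $K$, and let $\PP_0$ be the set of primes $q\nmid m_0$ that split completely in $L$. For $\xi\in L^\times$ and $\nu\geq1$, let $\PP(\xi,\nu)$ be the set of $q\in\PP_0$ such that, for some prime $\mathfrak q\mid q$ of $L$, the element $\xi$ is a unit at $\mathfrak q$ and is not a $\nu$-th power modulo $\mathfrak q$. Let $R(\xi)$ be the product of the rational primes lying below a prime at which $\xi$ is not a unit.

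\medskip\noindent{\bf Definition.} Let $C_0$ be a constant and $Y$ a large parameter. A set of primes is {\it of the first kind} if it is a fixed set which, up to finitely many primes, consists of the primes with Frobenius in a nonempty union of conjugacy classes of $\Gal(E/\Q)$, for some Galois number field $E\supseteq L$. A set is {\it of the second kind} if it equals $\PP(\xi,\ell)$, where $\ell$ is prime, $L$ contains no primitive $\ell$-th root of unity, $\xi$ is not an $\ell$-th power in $L$, and
$$\ell\leq C_0\log\log Y,\qquad R(\xi)^\ell\leq Y^{C_0}.$$

\begin{prop}\label{moduli}
Let $\PP$ be of the first or the second kind, and let $Y$ be sufficiently large.
\begin{enumerate}[{\rm (i)}]
\item For every $\epsilon\in(0,1)$ there is an $\eta_0>0$ with the following property. If $\PP$ is of the first kind, or if $R(\xi)^\ell\leq Y^{\eta_0}$, then there is a product $m\geq Y^{n+1}$ of distinct primes of $\PP$ with $\lambda(m)\leq Y^\epsilon$.
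\item Under Hypothesis Z there is always a product $m\geq Y^{n+1}$ of distinct primes of $\PP$ with $\lambda(m)\leq(\log Y)^{O(\log\log\log Y)}$.
\end{enumerate}
All constants, including the threshold for $Y$, are independent of $\xi$ and $\ell$.
\end{prop}

\begin{proof}
We first describe primes $q\in\PP$ with $q\equiv1\pmod d$ by means of an abelian extension $E_d/K'$ and an element $g_d$ of its Galois group.

For a set of the first kind, take $g$ in one of the given classes and let $K'$ be its fixed field. For $d$ prime to $D_E$, put $E_d=E(\mu_d)$, and let $g_d$ be the extension of $g$ that fixes $\mu_d$. In this case we set $\ell=R=1$ and $D=D_E$.

For a set of the second kind, put $K'=L(\mu_\ell)$, $E_d=K'(\mu_d,\xi^{1/\ell})$, $R=R(\xi)$ and $D=D_L$. The field $L(\xi^{1/\ell})$ has degree $\ell$ over $L$. It is not normal over $L$, for otherwise it would contain $L(\mu_\ell)$, whose degree over $L$ exceeds $1$ and divides $\ell-1$. Hence $\xi^{1/\ell}$ does not lie in the abelian extension $K'(\mu_d)$ of $L$. Let $g_d$ generate the group $\Gal(E_d/K'(\mu_d))$, which has odd order $\ell$.

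In both cases, a prime of $K'$ of degree one with Frobenius $g_d$ lies above a prime $q\in\PP$ with $q\equiv1\pmod d$, provided that $q\nmid m_0\ell dRD$ and $q$ is larger than a constant. We have $[K':\Q]\ll\ell$ and $[E_d:K']\ll\ell d$. In the second case the conductors of the characters of $\Gal(E_d/K')$ divide $d\ell^3R$. Therefore, in both cases,
\begin{equation}\label{cond}
\log\mathcal C\ll\ell\log(2\ell dR).
\end{equation}
For suitable $T$ and $\mathcal D$ we will show that
\begin{equation}\label{lower}
\pi_{g_d}(2dT)-\pi_{g_d}(dT)\gg\frac{T}{\ell\log T}\qquad(d\in\mathcal D).
\end{equation}
The primes of degree greater than one and the excluded primes contribute $O(\ell\sqrt{dT}+\ell\log Y)$ to the left side, which will be negligible. There are $O(\ell)$ primes of $K'$ above each $q$. Thus Lemma \ref{prachar} will give an integer $j\in[T,2T)$ with
\begin{equation}\label{many}
\#\{d\in\mathcal D:dj+1\in\PP\}\gg\frac{|\mathcal D|}{\ell^2\log T}.
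\end{equation}

(i) Let $T=\lceil Y^{\epsilon/2}\rceil$, and let $\mathcal D$ consist of the $d\leq(\log T)^3$ prime to $D$. By \eqref{cond},
$$\log\mathcal C\ll\eta_0\log Y+(\log\log Y)^2.$$
If $\eta_0$ is small and $Y$ is large, Theorem \ref{TZthm} applies for $t\geq T$, and its $O$-term is at most $1/10$ in absolute value.

Suppose that $\beta$ exists. For the first kind, it is a zero of a Hecke $L$-function of the fixed field $K'$. For the second kind, a real character is trivial on $g_d$. So $\beta$ is a zero of the zeta function of $K'(\mu_d)$, and hence of a Hecke $L$-function of the fixed field $L$. In either case the conductor has norm $(2\ell d)^{O(1)}$. The classical zero-free region and Siegel's theorem for a fixed field \cite{Fo} say that a real zero of a Hecke $L$-function with conductor of norm $f$ satisfies $1-\beta\gg_{\epsilon'}f^{-\epsilon'}$ for every $\epsilon'>0$. Hence $1-\beta\gg(\log T)^{-1/2}$, and $\Li(t^\beta)=o(\Li(t))$ for $t\geq T$.

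This proves \eqref{lower}. The right side of \eqref{many} tends to infinity. Let $m$ be a product of $A=\lceil2(n+1)/\epsilon\rceil$ of the primes $dj+1$. Then $m\geq T^A\geq Y^{n+1}$ and $\lambda(m)\leq2T(\log T)^{3A}\leq Y^\epsilon$.

(ii) Let $P$ be the product of the first $s=\lceil4\log\log Y\rceil$ primes not dividing $D$, and let $\mathcal D$ be the set of divisors of $P$. Then
$$P\geq|\mathcal D|=2^s\geq(\log Y)^{5/2},\qquad \log P\ll\log\log Y\,\log\log\log Y.$$
Take $T=P^b$ with $b=\lceil5/(1-\vartheta)\rceil$. By the conductor-discriminant formula, $\log D_{E_d}\leq[E_d:K']\log\mathcal C\ll\ell d\log Y$. For $t\leq2PT$, the error in \eqref{LO} is therefore
$$\ll(PT)^\vartheta\ell^2P\log Y\ll T^\vartheta P^3\leq T/P^2.$$
This proves \eqref{lower}. By \eqref{many} we obtain at least $(\log Y)^2$ primes $dj+1$ in $\PP$. Their product $m$ exceeds $Y^{n+1}$, and $\lambda(m)$ divides $jP$.
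\end{proof}

If $m$ is a product of distinct primes of $\PP_0$, then $(\OO/m\OO)^\times\cong((\Z/m\Z)^\times)^n$ has exponent $\lambda(m)$. The images of $U$ and of $\OO^\times$ in this group therefore have at most $\lambda(m)^n$ elements.

\section{Counting Spurious Pseudo-solutions}\label{countsec}

In this section $F$ is a fixed norm form, implied constants may depend on $F$, and $Y$ is sufficiently large. If $k=n$ then $\mathcal S(Y)$ is empty, so we assume $k<n$. By a subspace we mean a $\Q$-linear subspace of $K$.

\subsection{The First Modulus}

\begin{lemma}\label{linear}
Let $\gamma_1,\dots,\gamma_k\in\Lambda$ be linearly independent, with $\|\gamma_i\|\leq Y$, and let $W$ be their span. Let $m\geq Y^{n+1}$ be squarefree and prime to $m_0$. Suppose that $u\in U$ satisfies $u\gamma_i\in M+m\Lambda$ for all $i$. Then there are a prime $q\mid m$ and an $\alpha\in\OO$ such that
$$\alpha W=V\qquad\text{and}\qquad\alpha\equiv u\pmod{q\OO}.$$
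\end{lemma}

\begin{proof}
Consider the homomorphism of free abelian groups
\begin{equation}\label{Phi}
\Phi:\OO\to(\Lambda/M)^k,\qquad\alpha\mapsto(m_0\alpha\gamma_1,\dots,m_0\alpha\gamma_k).
\end{equation}
In fixed bases its matrix has entries $O(Y)$. Let $\Delta$ be a nonzero minor of the largest possible order. Then $|\Delta|\ll Y^n$, so some prime $q\mid m$ does not divide $\Delta$. The rank of $\Phi$ does not drop modulo $q$, and hence the kernel of $\Phi$ modulo $q$ is the reduction of $\ker\Phi$. Since $\Phi(u)\equiv0\pmod q$, there is an $\alpha\in\ker\Phi$ congruent to $u$ modulo $q$. It is nonzero and satisfies $\alpha W\subseteq V$. Both spaces have dimension $k$.
\end{proof}

\noindent{\bf Definition.} A subspace $W$ is a {\it translate} if it is spanned by elements of $\mathcal S(Y)$ and $\delta W=V$ for some $\delta\in K^\times$.

\begin{lemma}\label{first}
Let $m\geq Y^{n+1}$ be a product of distinct primes of $\PP_0$. Then $\mathcal S(Y)$ is covered by at most $\lambda(m)^n$ subspaces, each of which is a translate or has dimension less than $k$.
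\end{lemma}

\begin{proof}
For each $\gamma\in\mathcal S(Y)$ choose $u$ as in \eqref{pseudo}, and sort the $\gamma$ according to $u$ modulo $m$. There are at most $\lambda(m)^n$ classes, and a single $u$ satisfies \eqref{pseudo} for all members of a class. Any $k+1$ members of a class are linearly dependent modulo every prime factor of $m$. The minors of order $k+1$ of their coordinate matrix are thus divisible by $m$. They are $O(Y^{k+1})$, so they vanish. Hence a class spans a subspace of dimension at most $k$. If the dimension is $k$, this subspace is a translate by Lemma \ref{linear}.
\end{proof}

\subsection{The Second Modulus}

The set $K_0=\{\alpha\in K:\alpha V\subseteq V\}$ is a subfield of $K$. Let $\Sigma$ be the set of pairs $(\sigma,\tau)$ of embeddings $K\to L$ that agree on $K_0$, and define
$$\iota:K^\times\to(L^\times)^\Sigma,\qquad\iota(\alpha)=\left(\sigma(\alpha)/\tau(\alpha)\right)_{(\sigma,\tau)\in\Sigma}.$$
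The kernel of $\iota$ is $K_0^\times$.

Let $W$ be a translate, with $\delta W=V$. The element $\delta$ is unique up to $K_0^\times$, so $\iota(\delta)$ depends only on $W$. We have
\begin{equation}\label{notunit}
\iota(\delta)\notin\iota(U).
\end{equation}
Indeed, otherwise $uW=V$ for some $u\in U$, and $W$ would contain no spurious element. Let $B=B(W)$ be twice the determinant of the lattice $W\cap\Lambda$. Then $2\leq B\leq2Y^k$.

\begin{lemma}\label{kummer}
There is an integer $\nu\ll\log\log Y$ such that, for every $u_0\in U$, some coordinate $\xi$ of $\iota(\delta/u_0)$ has one of the following properties.
\begin{enumerate}[{\rm (a)}]
\item The set $\PP(\xi,\nu)$ is one of finitely many sets of the first kind, depending only on $F$.
\item The set $\PP(\xi,\nu)$ is of the second kind, with $C_0$ depending only on $F$, and $\nu\log R(\xi)\ll\log B$.
\end{enumerate}
\end{lemma}

\begin{proof}
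Let $\mathcal E=(\OO_L^\times)^\Sigma$, and suppose first that $\iota(\delta)\in\mathcal E$. Then $\delta^{[K:K_0]}/\N_{K/K_0}(\delta)$ is a unit of $K$. By \eqref{notunit}, the class of $\iota(\delta)$ is a nontrivial torsion element of the finitely generated group $\mathcal E/\iota(U)$. If $\nu_0$ is the order of the torsion subgroup, this class is not a $\nu_0$-th power. So some coordinate $\xi$ of $\iota(\delta/u_0)$ is not a $\nu_0$-th power in $L$.

Put $\nu=2\nu_0$, and let $E$ be generated over $L$ by all $\nu$-th roots of all units. It is finite and Galois over $\Q$. With finitely many exceptions, a prime belongs to $\PP(\xi,\nu)$ if and only if its Frobenius class contains an element of $\Gal(E/L)$ that fixes no $\nu$-th root of $\xi$. Such an element exists. Otherwise $\xi$ would be a $2\nu_0$-th power in almost all completions of $L$, and hence a $\nu_0$-th power in $L$ by the Grunwald--Wang theorem \cite[Chapter X]{AT}. Thus $\PP(\xi,\nu)$ is of the first kind. It depends only on the class of $\xi$ in the finite group $\OO_L^\times/(\OO_L^\times)^\nu$, so (a) holds.

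Now suppose that some coordinate $\sigma(\delta)/\tau(\delta)$ is not a unit. Let $g\geq1$ be the greatest common divisor of its valuations. Let $\nu=\ell$ be the least prime dividing neither $g$ nor the number of roots of unity in $L$, so that $\ell\ll\log(2g)$. The corresponding coordinate $\xi$ of $\iota(\delta/u_0)$ has the same valuations, and so it is not an $\ell$-th power.

By Minkowski's second theorem, $W$ is spanned by vectors of $\Lambda$ of norm $O(B)$. Forming the map \eqref{Phi} with these vectors and applying Cramer's rule, we may take $\delta\in\OO$ with $\|\delta\|\ll B^n$. For each prime $p\mid R(\xi)$, one of $\sigma(\delta)$ and $\tau(\delta)$ has valuation at least $g$ at a prime above $p$. Therefore $R(\xi)^g$ divides $\N_{L/\Q}(\delta)$, and
$$\ell\log R(\xi)\ll g\log R(\xi)\ll\log B\ll\log Y.$$
Since $R(\xi)\geq2$, we also get $g\ll\log Y$ and $\ell\ll\log\log Y$. So (b) holds.
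\end{proof}

\begin{lemma}\label{second}
Let $u_0$ run over representatives of $U/U^\nu$. Suppose that for each $u_0$, with $\xi$ as in Lemma \ref{kummer}, there is a product $m(u_0)\geq Y^{n+1}$ of distinct primes of $\PP(\xi,\nu)$ with $\lambda(m(u_0))\leq\lambda$. Then $\mathcal S(Y)\cap W$ is covered by at most $(\nu\lambda)^n$ subspaces of dimension less than $k$.
\end{lemma}

\begin{proof}
For each $\gamma\in\mathcal S(Y)\cap W$ choose $u$ satisfying \eqref{pseudo}, with $m$ the least common multiple of all the $m(u_0)$. Sort the $\gamma$ first by the representative $u_0$ of $u$, and then by $u$ modulo $m(u_0)$. There are at most $\nu^n\lambda^n$ classes.

Suppose that a class spans $W$. Let $u=u_0v^\nu$, with $v\in U$, be the unit chosen for one of its members. By Lemma \ref{linear} there are a prime $q\mid m(u_0)$ and an $\alpha\equiv u\pmod{q\OO}$ with $\alpha W=V$. Since $\iota(\alpha)=\iota(\delta)$, we obtain
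$$\iota(\delta/u_0)\equiv\iota(v)^\nu$$
modulo every prime of $L$ above $q$. In particular $\xi$ is a $\nu$-th power modulo all these primes. This contradicts $q\in\PP(\xi,\nu)$.
\end{proof}

\subsection{Proofs of Theorems \ref{mainB} and \ref{mainC}}

A subspace of dimension less than $k$ contains $O(Y^{k-1})$ points of $\Lambda$ of norm at most $Y$. A translate $W$ contains $O(Y^k/B(W))$ such points, because all successive minima of $W\cap\Lambda$ are at most $Y$.

Let $\eta_0$ be given by Proposition \ref{moduli}(i) for $\epsilon=1/(3n)$. Choose $\eta_1\in(0,1/2]$ so small that, in case (b) of Lemma \ref{kummer}, the inequality $B\leq Y^{\eta_1}$ implies $R(\xi)^\nu\leq Y^{\eta_0}$. If $B(W)\leq Y^{\eta_1}$, then Lemma \ref{second} applies with $\lambda=Y^{1/(3n)}$, and $|\mathcal S(Y)\cap W|\ll Y^{k-1/2}$. If $B(W)>Y^{\eta_1}$, then $|\mathcal S(Y)\cap W|\ll Y^{k-\eta_1}$. So every subspace in Lemma \ref{first} contains $O(Y^{k-\eta_1})$ elements of $\mathcal S(Y)$.

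The set $\PP_0$ is of the first kind. Choose the modulus in Lemma \ref{first} by Proposition \ref{moduli}(i) with $\epsilon=\eta_1/(2n)$. We obtain
$$|\mathcal S(Y)|\ll Y^{k-\eta_1/2}.$$
By Lemma \ref{spurious}, with $Y$ a suitable constant multiple of $Z^{1/n}$, this proves the first assertion of Theorem \ref{mainC}, and Theorem \ref{mainB}(i).

There are $\gg Z^{k/n}$ nonzero elements $\gamma\in M$ with $\|\gamma\|\leq Z^{1/n}$ and $|a\N(\gamma)|\leq Z$. Those of a given norm generate $O_\epsilon(Z^\epsilon)$ fractional ideals. The logarithms of the absolute values of their conjugates are $O(\log Z)$, so each ideal arises $O((\log Z)^n)$ times. Hence $F$ represents $\gg_\epsilon Z^{k/n-\epsilon}$ integers $|h|\leq Z$, for every $\epsilon>0$. This gives the second assertion of Theorem \ref{mainC}.

Finally, assume Hypothesis Z and let $k=2$. Use Proposition \ref{moduli}(ii) in both Lemma \ref{first} and Lemma \ref{second}. We find that $\mathcal S(Y)$ is covered by $(\log Y)^{O(\log\log\log Y)}$ lines through the origin. The values $a\N(\gamma)$ on such a line lie in one coset of $(\Q^\times)^n$, and a coset contains at most two integers free of $n$-th powers. This proves Theorem \ref{mainB}(ii). \qed

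\section{Ray Class Characters of Most Fields}\label{sievesec}

From now on the field varies, and implied constants depend only on $n$ unless indicated otherwise. Let $\Cl_m$ be the ray class group of $K$ modulo the integer $m$, with no conditions at the real places. We regard a character $\chi$ of $\Cl_m$ also as a character of $G_K=\Gal(\overline\Q/K)$ and as an id\`ele class character.

\medskip\noindent{\bf Definition.} We call $\chi$ a {\it norm character} if it extends to a character of $G_\Q$. Equivalently, $\chi=\psi\circ\N$ for an id\`ele class character $\psi$ of $\Q$ of finite order.

\medskip
Put $a_\chi(p)=\sum_{\N\mathfrak p=p}\chi(\mathfrak p)$ for primes $p\nmid mD_K$, and $a_\chi(p)=0$ for the other primes. Let
$$S(\chi,P)=\sum_{p\leq P}a_\chi(p).$$

\begin{prop}\label{sieve}
There is a $\kappa=\kappa(n)\in(0,1/10)$ with the following property. Let $X$ be large and $(\log X)^{2/\kappa}\leq P\leq2X$. Consider the fields $K$ of degree $n$ with $D_K\leq X^{2n}$ that have no subfields other than $\Q$ and $K$. Up to isomorphism, fewer than $X^{1/2}$ of them admit an integer $m\leq X$ and a character $\chi$ of $\Cl_m$, not a norm character, with $|S(\chi,P)|>P^{1-\kappa}$.
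\end{prop}

\begin{proof}
Suppose that there are $J=\lceil X^{1/2}\rceil$ such fields $K_j$, with moduli $m_j$ and characters $\chi_j$. Let $\rho_j$ be the representation of $G_\Q$ induced from $\chi_j$. For $p\nmid m_jD_{K_j}$, its trace at the Frobenius of $p$ is $a_{\chi_j}(p)$.

We claim that each $\rho_i$ has a constituent in common with only $O(1)$ of the $\rho_j$. Let $\rho$ be an irreducible constituent of $\rho_j$. By Frobenius reciprocity, its restriction to $G_{K_j}$ contains $\chi_j$. The subgroup $G_{K_j}$ is maximal. If it did not contain $\ker\rho$, we would have $G_{K_j}\ker\rho=G_\Q$. The restriction would then be irreducible, and hence equal to $\chi_j$, making $\chi_j$ a norm character. Therefore $K_j$ corresponds to a subgroup of index $n$ in the finite group $\rho(G_\Q)$. By Jordan's theorem this group has an abelian subgroup of index $O(1)$, and a finite abelian linear group of degree at most $n$ needs at most $n$ generators. So $\rho(G_\Q)$ is generated by $O(1)$ elements and has $O(1)$ subgroups of index $n$. The claim follows.

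Put $b_j(d)=\mu^2(d)\prod_{p\mid d}a_{\chi_j}(p)$ and, for $N\geq2$,
$$R_{ij}=\sum_{d\geq1}b_i(d)\overline{b_j(d)}\,e^{-d/N}.$$
Since $|a_{\chi_j}(p)|\leq n$, we always have $R_{ij}\ll N(\log N)^{n^2}$.

Suppose that $\rho_i$ and $\rho_j$ have no common constituent. By Mackey's formula, $\rho_i\otimes\overline{\rho_j}$ is a sum of representations induced from characters, and none of these characters is trivial. So $L(s,\rho_i\otimes\overline{\rho_j})$ is a product of entire Hecke $L$-functions. It has degree $n^2$ and conductor $X^{O(1)}$, and by the convexity bound it is $\ll(X|s|)^{O(1)}$ for $\Re s\geq3/4$. We have
$$\sum_db_i(d)\overline{b_j(d)}\,d^{-s}=L(s,\rho_i\otimes\overline{\rho_j})\prod_pH_p(s),$$
where each $H_p$ is a polynomial in $p^{-s}$. For $\Re s\geq3/4$ we have $H_p(s)=1+O(p^{-3/2})$ if $p\nmid m_im_jD_{K_i}D_{K_j}$. For the $O(\log X/\log\log X)$ other primes, $|H_p(s)|\leq2^{n^2}$. The product is thus holomorphic and $O(X)$ in this half-plane. Multiplying by $\Gamma(s)N^s$ and integrating along $\Re s=3/4$, we get
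$$R_{ij}\ll X^{C_1}N^{3/4}$$
for some $C_1=C_1(n)>0$.

Set $\kappa=1/(40C_1+30)$. Let $r$ be the least integer with $P^r\geq X^{4C_1+2}$, and take $N=P^r$. Then $N\leq2X^{4C_1+3}$, and $r\ll\log X$ gives $r\leq P^\kappa$. For every $i$ we now have $\sum_j|R_{ij}|\ll N(\log N)^{n^2}$. This bounds the largest eigenvalue of $(R_{ij})$, which is the Gram matrix of the vectors $(b_j(d)e^{-d/2N})_d$. Let $B_j$ be the sum of $b_j(d)$ over all products $d$ of $r$ distinct primes up to $P$. These $d$ are at most $N$, so
\begin{equation}\label{largesieve}
\sum_{j=1}^J|B_j|^2\ll N^2(\log N)^{n^2}.
\end{equation}

Write $S=S(\chi_j,P)$. The number $B_j$ is the coefficient of $z^r$ in $\prod_{p\leq P}(1+za_{\chi_j}(p))$. On the circle $|z|=r/|S|\leq P^{2\kappa-1}$, this product equals $e^{zS}(1+O(P^{4\kappa-1}))$. By Cauchy's estimate and Stirling's formula,
$$B_j=\frac{S^r}{r!}\left(1+O\left(\sqrt r\,P^{4\kappa-1}\right)\right).$$
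Hence $|B_j|\gg(|S|/r)^r\geq N^{1-2\kappa}$. Now \eqref{largesieve} gives
$$J\ll N^{4\kappa}(\log N)^{n^2}\ll X^{2/5}(\log X)^{n^2},$$
which is false for large $X$.
\end{proof}

\section{Locally Represented Integers}\label{localsec}

{\bf Definition.} A binary form $F$ {\it splits} modulo a prime $q$ if $q\nmid a_0$ and $F(x,1)$ has $n$ distinct roots in $\F_q$.

\medskip
The proportion of forms over $\F_q$ that split is $(q-1)\binom qn/q^{n+1}$. It is at least $1/(2\cdot n!)$ when $q$ is large.

\begin{lemma}\label{local}
Let $X,Z\to\infty$ with $Z\leq X$. For all but $o(X^{n+1})$ forms $F$ with $H(F)\leq X$, the equation $F(x,y)=h$ is locally soluble for at least $Z/(\log Z)^4$ integers $h$ with $0<|h|\leq Z$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. The forms with no simple linear factor over an algebraically closed field make up a closed set of dimension $\lfloor n/2\rfloor+1$, and hence of codimension at least $2$. By Ekedahl's sieve \cite{Ek}, there is a $p_0$ such that all but a proportion $\epsilon$ of our forms have a simple linear factor over $\overline\F_p$ for every $p>p_0$. We take $p_0$ large in terms of $n$.

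For such a form, let $p>p_0$ and $p\nmid h$. By Eisenstein's criterion, $hz^n-F(x,y)$ is absolutely irreducible over $\F_p$. By Weil's bound, the affine curve $F(x,y)=h$ has a point over $\F_p$. This point is smooth by Euler's identity, so it lifts to $\Z_p$. If instead $p\mid h$ and $F$ splits modulo $p$, then a root of $F(x,1)$ gives a smooth point, which again lifts.

It remains to arrange solubility at the small primes and over $\R$. Put $Q=\prod_{p\leq p_0}p^{2n}$. After discarding a further proportion $\epsilon$ of the forms, we may write $a_0=h_0a'$, where $a'>0$ is prime to $Q$, the prime factors of $h_0$ divide $Q$, and $0<|h_0|\leq C_\epsilon$. Consider $h=h_0p_1p_2p_3$, where the $p_i\leq(Z/C_\epsilon)^{1/3}$ are primes modulo which $F$ splits, and
$$p_1\equiv p_2\equiv1,\qquad p_3\equiv a'\pmod Q.$$
Then $h/a_0$ is an $n$-th power in $\R$, and in $\Z_p^\times$ for $p\leq p_0$. So $F(x,0)=h$ is soluble at these places, and $F(x,y)=h$ is locally soluble.

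For distinct primes $p,p'\leq Z^{1/3}$, the forms of height at most $X$ are equidistributed modulo $pp'$ up to a factor $1+O(X^{-1/3})$. By Chebyshev's inequality, all but $o(X^{n+1})$ of them split modulo $\gg_\epsilon Z^{1/3}/\log Z$ of the primes up to $(Z/C_\epsilon)^{1/3}$ in each reduced class modulo $Q$. This gives $\gg_\epsilon Z/(\log Z)^3$ values of $h$. Since $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\section{Completing the proofs}\label{finalsec}

\begin{prop}\label{upper}
Let $n\geq3$. There are constants $c',C>0$ such that the following holds whenever $X$ is large and $\exp(C(\log\log X)^2)\leq Z\leq X$. For all but $O(X^{n+1}e^{-c'\sqrt{\log Z}})$ forms $F$ with $H(F)\leq X$, the equation $F(x,y)=h$ is unobstructed for only $O(Ze^{-c'\sqrt{\log Z}})$ integers $h$ with $0<|h|\leq Z$.
\end{prop}

\begin{proof}
With $\kappa$ as in Proposition \ref{sieve}, put
$$C=4/\kappa^2,\qquad A=n+2,\qquad P_0=e^{\sqrt{\log Z}},\qquad T=\lfloor P_0^{\kappa/(2A+3)}\rfloor.$$
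Then $P_0\geq(\log X)^{2/\kappa}$. By the Siegel--Walfisz theorem and Lemma \ref{prachar}, there are an integer $j\in[T,2T)$ and a set $\mathcal R$ of $w=\lceil\log T\rceil$ primes of the form $dj+1$ with $d\leq(\log T)^3$. Their product is at most $T^{2w}\leq X$.

\smallskip\noindent{\it The exceptional forms.} We discard three sets of forms.

First we discard the forms with $a_0=0$ and those whose Galois group is not $S_n$. By the quantitative Hilbert irreducibility theorem \cite{Co}, there are $O(X^{n+1/2}\log X)$ of them. For the others, $K=\Q(\theta)$ has no intermediate subfields, and $D_K\leq X^{2n}$ since $D_K$ divides the discriminant of $F$.

Next we discard the forms whose field is among those counted in Proposition \ref{sieve} for some power $P$ of $2$ with $P_0\leq P\leq2X$. There are $O(X^{1/2}\log X)$ such fields. A field of degree $n$ has $O(H^{2n})$ elements of absolute Weil height at most $H$, uniformly in the field \cite{LM}. The roots of an irreducible form with content $f$ and height at most $X$ have Weil height $O((X/f)^{1/n})$. Summing over $f$, we see that each field arises from $O(X^2)$ forms. So we lose $O(X^{5/2}\log X)$ forms.

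Finally we discard the forms that split modulo fewer than $A$ primes of $\mathcal R$. By the Chinese remainder theorem, their number is
$$\ll X^{n+1}w^A\left(1-\frac1{2\cdot n!}\right)^{w-A}.$$
All three bounds are acceptable if $c'$ is small.

Let $F$ be a remaining form, and let $m$ be a product of $A$ primes of $\mathcal R$ modulo which it splits. These primes split completely in $K$, and
\begin{equation}\label{sizes}
T^A\leq m\leq T^{A+1},\qquad\lambda(m)\leq2T(\log T)^{3A}.
\end{equation}

\smallskip\noindent{\it The admissible ray classes.} Let $f$ be the content of $F$, and put $\mathfrak j=\OO+\theta\OO$. This fractional ideal is prime to $m$, and it has norm $f/|a_0|$ by Gauss's lemma. Let $\Omega\subseteq\Cl_m$ be the set of classes of the ideals $(x-\theta y)\mathfrak j^{-1}$, where $x,y\in\Z$ and $\gcd(F(x,y),m)=1$. Then $|\Omega|\leq m^2$, and $\Omega$ is stable under multiplication by the classes of rational integers prime to $m$.

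Only $O(Z/T)$ integers $0<|h|\leq Z$ have a factor in common with $m$. Suppose that $h$ is prime to $m$ and that $F(x,y)=h$ is unobstructed. With $\gamma_m$ as in Lemma \ref{CFT}, the ideal $\mathfrak a=\gamma_m\mathfrak j^{-1}$ is integral and has norm $|h|/f$. Its class lies in $\Omega$, because $\gamma_m\equiv x-\theta y\pmod m$ for suitable integers $x,y$. So it suffices to count the integers up to $Z$ that are norms of integral ideals with class in $\Omega$.

Write the characteristic function of $\Omega$ as $\sum_\chi c_\chi\chi$, summed over the characters of $\Cl_m$. Then $|c_\chi|\leq m^2/|\Cl_m|$. We claim that
\begin{equation}\label{fourier}
\sum_\chi|c_\chi|\leq m^2\leq\frac{P_0^\kappa}T,\qquad\sum_{\chi\text{ a norm character}}|c_\chi|\ll\frac1T.
\end{equation}
The first bound follows from \eqref{sizes}. For the second, let $G\subseteq\Cl_m$ be the subgroup of classes of principal ideals. It is the quotient of $(\OO/m\OO)^\times$ by the image of $\OO^\times$, so $|G|\geq\varphi(m)^n/\lambda(m)^n$.

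If $c_\chi\neq0$, then $\chi$ is trivial on the classes of rational integers prime to $m$. If also $\chi=\psi\circ\N$, let $\psi_m$ be the restriction of $\psi$ to $\prod_{q\mid m}\Z_q^\times$. It determines the restriction of $\chi$ to $G$, and it satisfies $\psi_m^n=1$. There are at most $n^A$ choices for $\psi_m$, and each character of $G$ has $|\Cl_m|/|G|$ extensions to $\Cl_m$. Since $n\geq3$ and $\varphi(m)\gg m$, the second sum in \eqref{fourier} is at most
$$\frac{n^Am^2}{|G|}\ll\frac{\lambda(m)^n}m\ll\frac1T.$$

\smallskip\noindent{\it Counting the norms.} The number of integers up to $Z$ with no prime factor above $P_0$ is $\ll Z\exp(-\log Z/(2\log P_0))=Ze^{-\frac12\sqrt{\log Z}}$; see \cite[Theorem III.5.1]{Te}. The number divisible by the square of a prime above $P_0$, or by a prime above $P_0$ dividing $D_K$, is $\ll Z\log X/P_0\ll Z/T$.

Every other norm that we have to count belongs to an ideal $\mathfrak p\mathfrak b$ with class in $\Omega$, where $\N\mathfrak p=p>P_0$ is prime and $p\nmid mD_K$. Fix $\mathfrak b$, and let $P$ be the least power of $2$ with $P\geq Z/\N\mathfrak b$. Then $P_0\leq P\leq2X$. We have $|S(\chi,P)|\leq P^{1-\kappa}$ unless $\chi$ is a norm character, and $|S(\chi,P)|\leq nP$ always. By \eqref{fourier}, the number of choices for $\mathfrak p$ is at most
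$$\sum_\chi c_\chi\,\chi(\mathfrak b)\,S(\chi,P)\ll\frac PT+\frac{P_0^\kappa}TP^{1-\kappa}\ll\frac Z{T\,\N\mathfrak b}.$$
The sum of $1/\N\mathfrak b$ over $\N\mathfrak b\leq Z$ is at most $\prod_{p\leq Z}(1-1/p)^{-n}\ll(\log Z)^n$. We obtain $O(Z(\log Z)^n/T)$ norms, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Take $Z=X$. By Proposition \ref{upper}, the number of unobstructed equations of height at most $X$ is $O(X^{n+2}e^{-c'\sqrt{\log X}})$. By Lemma \ref{local}, the number of locally soluble ones is $\gg X^{n+2}/(\log X)^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainD}]
The first assertion follows from Proposition \ref{upper} and Lemma \ref{local}, with $c=c'/2$.

For the second, note that being locally soluble and being unobstructed are invariant under $\GL_2(\Z)$. By \cite[Theorem 2.1]{BS} and its proof, the number of classes of irreducible quartic forms with $\mathcal H(F)<X^6$ is asymptotic to $vX^5$. Here $v$ is the volume of a fundamental domain for $\GL_2(\Z)$ acting on the real quartic forms with nonzero discriminant and $\mathcal H<1$.

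Given $\epsilon>0$, choose a bounded Jordan measurable subset of such a domain with volume at least $(1-\epsilon)v$. Its dilate by $X$ contains at least $(1-\epsilon-o(1))vX^5$ irreducible integral forms. They are pairwise inequivalent and satisfy $H(F)\leq C_\epsilon X$ for some $C_\epsilon\geq1$. By Proposition \ref{upper} and Lemma \ref{local}, applied with $C_\epsilon X$ in place of $X$, all but $o(X^5)$ of them have the required property. We conclude by letting $\epsilon\to0$.
\end{proof}

\end{document}
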